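\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\PP}{\mathcal{P}_2}
\newcommand{\M}{\mathcal{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Dir}{{\rm Dir}}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
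\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{Harmonic maps valued in Wasserstein spaces are H\"older continuous up to dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u:\Omega\subset\R^d\to\PP(Y)$ minimize the Dirichlet energy, where $Y$ is a closed subset of a separable Hilbert space or a compact Riemannian manifold. We prove that $u$ is locally H\"older continuous when $d\le5$, with an exponent and a constant independent of $Y$. In every dimension $|\nabla u|$ belongs to $H^1_\loc$, and the singular set has Hausdorff dimension at most $d-6$. The threshold is optimal: $x\mapsto\delta_{x/|x|}$ is a minimizer from the unit ball of $\R^6$ to $\PP(\Sp^5)$. In dimension seven there are also minimizers valued in $\PP(\R^n)$ whose H\"older exponent is of order $n^{-2}$. The regularity results hold in any complete separable metric space with Euclidean tangents and a contracting barycenter map, with no curvature bound and no local compactness.
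\end{abstract}

\medskip
\textbf{MSC [2020] Primary 58E20, 49Q22 Secondary 35B65, 53C23}

\section{Introduction}

Consider a smooth harmonic map $u$ from a domain $\Omega\subset\R^d$ to a Riemannian manifold. If the target has non-positive curvature, Bochner's formula makes $|\nabla u|^2$ subharmonic and an interior Lipschitz bound follows. This bound persists for energy minimizers valued in metric spaces of non-positive curvature (NPC) \cite{GS,KS}. In positive curvature, minimizers can be discontinuous as soon as $d=3$. For a compact smooth target their singular set has codimension at least three, and it is empty if the image lies in a compact region carrying a strictly convex function \cite{SU}. The latter fact rests on the \emph{Ishihara property} \cite{Ish}: convex functions are subharmonic along harmonic maps.

Brenier \cite{Bre} introduced harmonic maps valued in the Wasserstein space $\PP(D)$, with $D\subset\R^n$ compact and convex, as an extension of optimal transport to several ``time'' variables. Lavenant \cite{Lav} identified Brenier's energy with that of Korevaar and Schoen and solved the Dirichlet problem. Lavenant, Monsaingeon, Tamanini and Vorotnikov \cite{LMTV} then proved the Ishihara property for every minimizer in every complete metric space, for functions generating an EVI gradient flow, and thereby settled Brenier's conjectures on the entropy. Further developments can be found in \cite{Lav2,KLV}.

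These works leave open whether such maps are \emph{continuous}. To our knowledge this was unknown even for $d=n=2$, apart from special families of boundary data such as the elliptically contoured distributions of \cite{Lav}. The Wasserstein space is infinite-dimensional and has no upper curvature bound, so neither \cite{KS} nor \cite{SU} applies. The closest regularity theorem is the H\"older continuity of Almgren's $Q$-valued minimizers \cite{Alm,DLS}, which take values in the empirical measures with $Q$ atoms. Its exponent degenerates as $Q\to\infty$, as $z\mapsto z^{1/Q}$ shows already in the plane. Since empirical measures are dense in $\PP(\R^n)$, one might expect no regularity at all.

\textbf{We prove that harmonic maps valued in Wasserstein spaces are H\"older continuous when $d\le5$, with estimates independent of the ground space, and that this range of dimensions is optimal.} In higher dimensions the singular set has codimension at least six. In all dimensions we obtain the second-order estimate
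\begin{equation}\label{eq:second}
\int_\Omega\eta^2\,\big|\nabla|\nabla u|\big|^2\,\rd x\le(d-1)\int_\Omega|\nabla\eta|^2\,|\nabla u|^2\,\rd x,\qquad\forall\eta\in C_c^\infty(\Omega).
\end{equation}
As in \cite{LMTV}, the target is an abstract metric space. Its one essential feature is a contracting barycenter map, which in a Wasserstein space is the mixture of measures.

The competitors in \cite{LMTV} are built by running a gradient flow in the target for a time depending on $x$. Here we average in the source, over a radius depending on $x$:
\[
u_\eps(x)=\text{barycenter of the random point }u\big(x+\eps\eta(x)Z\big),
\]
where $Z$ is uniform on a sphere. This map does not change if $Z$ is replaced by $R(x)Z$, for any field of rotations $R$. The main observation is that \emph{a different field of rotations may be used to estimate each partial derivative of $u_\eps$}. This freedom reflects the failure of the superposition principle for $d\ge2$ found in \cite{Lav}, which thus becomes a source of regularity. It leads to a stability inequality that is linear in the pulled-back metric and contains no curvature term (Proposition~\ref{prop:key}).

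The way we exploit this inequality follows the theory of stable harmonic maps into spheres \cite{SU2,KaS} and of stable semilinear equations \cite{CFRS}, together with the covering argument of \cite{CN}. For $d=2$, another route to some H\"older exponent in metric targets goes through quadratic isoperimetric inequalities \cite{LW2}. Our singular example is an analogue of the equator map of \cite{JK}. Our examples over flat ground spaces are inspired by the realization of compact Lie groups as quotients of a Hilbert space \cite{TT}.

\begin{rmk}[Almgren's problem does not converge to Brenier's]
It is asked in \cite[Section 1.2]{Lav} whether the Dirichlet problem in the Wasserstein space is the limit of the $Q$-valued ones as $Q\to\infty$. The answer is negative. On the unit disc, $u(z)=\frac12(\delta_{\sqrt z}+\delta_{-\sqrt z})$ minimizes the energy among $Q$-valued maps for every even $Q$. This follows from the calibration argument for complex varieties \cite{Spa}, which is insensitive to multiplicities. But $|\nabla u|=(2|z|)^{-1/2}$ violates \eqref{eq:second}, so the infimum in $\PP(\R^2)$ is strictly smaller.
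\end{rmk}

Section~\ref{s2} gives the assumptions and the statements, and Section~\ref{s3} collects background material. The regularity theorems are proved in Section~\ref{s4} and the examples are treated in Section~\ref{s5}. Two computations needed for the examples are deferred to Appendix~\ref{ap}.

\section{Main statements}\label{s2}

\subsection*{Setting}

Throughout, $\Omega\subset\R^d$ is a bounded Lipschitz domain with $d\ge2$, and $(\X,\sfd)$ is a complete separable metric space. For such a space, $\PP(\X)$ is the set of Borel probability measures with finite second moment, with the quadratic Wasserstein distance $W_2$. The canonical basis of $\R^d$ is $(\be_i)$. For matrices we write $A:B=\tr(A^TB)$ and $A[\xi]=\langle A\xi,\xi\rangle$, and $a\otimes b=ab^T$.

The Korevaar--Schoen energy of $u\in L^2(\Omega,\X)$ is
\[
\Dir(u):=\lim_{\eps\to0}\frac1{2c_d\,\eps^{d+2}}\iint_{\{x,y\in\Omega,\ |x-y|\le\eps\}}\sfd^2(u(x),u(y))\,\rd x\rd y,\qquad c_d:=\frac1d\int_{B_1}|z|^2\rd z,
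\]
and $H^1(\Omega,\X)$ is the set of maps with finite energy. Such a map has a trace on $\partial\Omega$. At a.e.\ $x$ it also has an approximate metric differential $\md_xu$, which is a seminorm on $\R^d$ (see Section~\ref{s3}).

\begin{defi}
A map $u\in H^1(\Omega,\X)$ is \emph{harmonic} if $\Dir(u)\le\Dir(v)$ for every $v\in H^1(\Omega,\X)$ with the same trace.
\end{defi}

This is the notion used in \cite{Lav,LMTV}. We make two assumptions on the target.
\begin{enumerate}[label={(A\arabic*)}]
\item\label{A1} \emph{Barycenters.} There is a $1$-Lipschitz map $\bary:\PP(\X)\to\X$ with $\bary(\delta_p)=p$ for all $p\in\X$.
\item\label{A2} \emph{Euclidean tangents.} For every $v\in H^1(\Omega,\X)$ and a.e.\ $x$, the function $(\md_xv)^2$ is a quadratic form.
\end{enumerate}
Conditions of the first type are studied in \cite{Stu,MN}, and the second is property (ET) of \cite{LW}. Both hold in NPC spaces. By Lemma~\ref{lem:wass} they also hold for
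\begin{itemize}
\item $\X=\PP(Y)$, with $Y$ a closed subset of a separable Hilbert space or a compact Riemannian manifold;
\item every closed subset of such a $\PP(Y)$ that is convex for mixtures, so that bounds on the density or prescribed marginals are allowed.
\end{itemize}
Under \ref{A2} we define a field of positive semidefinite symmetric matrices $g_u$, and the energy density, by
\[
g_u(x)[\xi]=\md_xu(\xi)^2,\qquad e_u=|\nabla u|^2:=\tr g_u.
\]
Then $\Dir(u)=\frac12\int_\Omega e_u$. For $B_r(x)\subset\Omega$ we set
\[
\theta(x,r):=r^{2-d}\int_{B_r(x)}|\nabla u|^2.
\]

\subsection*{The main results}

In the next three theorems $\X$ satisfies \ref{A1}--\ref{A2} and $u\in H^1(\Omega,\X)$ is harmonic. Nothing further is assumed on the boundary values.

\begin{theo}[H\"older continuity]\label{thm:holder}
Let $\alpha=\frac{6-d}5$ if $d\in\{3,4,5\}$, and let $\alpha\in(0,1)$ be arbitrary if $d=2$. Then $u$ has a locally $\alpha$-H\"older representative. Whenever $B_R(x_0)\subset\Omega$,
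\begin{equation}\label{eq:holder}
\sfd(u(x),u(y))\le C\,\theta(x_0,R)^{1/2}\left(\frac{|x-y|}R\right)^\alpha,\qquad\forall x,y\in B_{R/2}(x_0),
\end{equation}
where $C$ depends only on $d$ and $\alpha$.
\end{theo}

\begin{theo}[Second-order regularity]\label{thm:second}
In every dimension, $|\nabla u|\in H^1_\loc(\Omega)$ and \eqref{eq:second} holds.
\end{theo}

We call $x\in\Omega$ \emph{regular} if $\theta(x,r)=O(r^{2\alpha})$ as $r\to0$ for some $\alpha>0$. By the Poincar\'e inequality, $u$ is then $\alpha$-H\"older at $x$ in quadratic mean. The other points form the singular set $\Sing(u)$.

\begin{theo}[Size of the singular set]\label{thm:sing}
If $d\ge6$, the Hausdorff dimension of $\Sing(u)$ is at most $d-6$.
\end{theo}

The restrictions on the dimension cannot be relaxed.

\begin{theo}[A singular harmonic map]\label{thm:sphere}
Let $d=6$ and endow $\Sp^5$ with its geodesic distance. The map $u_*:B_1\to\PP(\Sp^5)$, $u_*(x)=\delta_{x/|x|}$, is the unique harmonic map with its boundary values.
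\end{theo}

The same threshold appears when the ground space is flat.

\begin{theo}[Flat ground spaces]\label{thm:flat}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
\item For $d=6$ there is a sequence of harmonic maps $B_1\to\PP(\R^{36N})$, $N\to\infty$, with bounded energies and no common modulus of continuity on $B_{1/2}$.
\item For $d=7$ and every large $N$ there is a harmonic map $u:B_1\to\PP(\R^{8N})$, with Lipschitz boundary values and with all $u(x)$ supported in a fixed ball, such that
\[
W_2(u(x),\delta_0)=\sqrt N\,|x|^{\alpha_N},\qquad\text{where }\alpha_N>0\text{ and }\alpha_N(\alpha_N+5)=6/N^2.
\]
\item For $d=7$ there is a harmonic map $B_1\to\PP(\ell^2)$ that is not H\"older continuous at the origin, for any exponent.
\end{enumerate}
\end{theo}

\begin{rmk}
Adding dummy variables transfers these examples to higher dimensions. Hence the bound $d-6$ is attained, and \eqref{eq:holder} holds in $\PP(\R^n)$ uniformly in $n$ if and only if $d\le5$. By (ii), Lipschitz regularity fails in the original setting of \cite{Bre,Lav}. By (iii), a uniformly convex function on the target, here the second moment, no longer guarantees H\"older continuity in infinite dimension.
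\end{rmk}

\begin{rmk}
We do not claim that the exponents in Theorem~\ref{thm:holder} are optimal, nor that $\Sing(u)$ is closed. For $d\ge6$ and a fixed $n$, we do not know whether harmonic maps valued in $\PP(\R^n)$ are continuous, with a modulus depending on $n$.
\end{rmk}

\section{Some useful properties of Sobolev maps and Wasserstein spaces}\label{s3}

\subsection*{Metric-valued Sobolev maps}

The following facts hold for any $v\in H^1(\Omega,\X)$; see \cite[Section 1]{KS}, \cite{Res} and \cite[Sections 3 and 4]{LW}.
\begin{enumerate}[label={(F\arabic*)}]
\item\label{F1} \emph{Differentiability.} For a.e.\ $x$ there is a set of density one at $x$ on which
\[
\sfd(v(y),v(z))=\md_xv(y-z)+o(|y-x|+|z-x|).
\]
Moreover $\Dir(v)=\frac1{2c_d}\int_\Omega\int_{B_1}\md_xv(z)^2\,\rd z\rd x$.
\item\label{F2} \emph{Composition.} If $\Phi$ is a bi-Lipschitz diffeomorphism, then $v\circ\Phi$ is Sobolev and $\md_x(v\circ\Phi)=\md_{\Phi(x)}v\circ D\Phi(x)$ a.e. If $f$ is an $L$-Lipschitz map on $\X$, then $f\circ v$ is Sobolev and $\md_x(f\circ v)\le L\md_xv$ a.e.
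\item\label{F3} \emph{Restriction to lines.} Given $\xi\in\R^d$, a representative of $v$ is absolutely continuous on a.e.\ line parallel to $\xi$, with speed $\md_xv(\xi)$. On a ball the same holds along a.e.\ ray away from the center, and the endpoint is the trace. Conversely, let $w\in L^2(\Omega,\X)$ and $h_1,\dots,h_d\in L^2(\Omega)$ satisfy
\begin{equation}\label{eq:lines}
\sfd(w(x),w(x+t\be_i))\le\int_0^th_i(x+s\be_i)\,\rd s
\end{equation}
for all $i$, all $t>0$ and a.e.\ $x$ such that the segment lies in $\Omega$. Then $w\in H^1(\Omega,\X)$ and $\md_xw(\be_i)\le h_i(x)$ a.e.
\item\label{F4} \emph{Compactness.} If $\X$ is compact, a sequence with bounded energies and a fixed trace has a subsequence converging in $L^2(\Omega,\X)$. The limit has the same trace, and $\Dir$ is lower semicontinuous.
\end{enumerate}

\subsection*{Wasserstein spaces}

We use the superposition principle for curves \cite{Lis}. If $(\mu_t)$ is an absolutely continuous curve in $\PP(Y)$ on a compact interval, with square-integrable speed, there is a random absolutely continuous curve $(\gamma_t)$ in $Y$ such that
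\begin{equation}\label{eq:lisini}
\Law(\gamma_t)=\mu_t\ \text{ for all }t,\qquad\EE|\dot\gamma_t|^2=|\dot\mu_t|^2\ \text{ for a.e.\ }t.
\end{equation}

\begin{lem}\label{lem:wass}
Let $Y$ be a closed subset of a separable Hilbert space or a compact Riemannian manifold. Every closed subset $\X$ of $\PP(Y)$ that is convex for mixtures satisfies \ref{A1}--\ref{A2}. If $Y$ is a compact connected submanifold of $\R^n$, its geodesic and chordal distances give the same Sobolev maps into $\PP(Y)$, with the same metric differentials.
\end{lem}

\begin{proof}
The mixture $\bary(\Lambda):=\int\mu\,\rd\Lambda(\mu)$ is $1$-Lipschitz because $W_2^2$ is jointly convex \cite[Theorem 4.8]{Vil}. It maps $\PP(\X)$ into $\X$ since finitely supported measures are dense in $\PP(\X)$. This gives \ref{A1}.

Let $Y$ lie in a Hilbert space, and let $\mu_0,\dots,\mu_3\in\X$. By gluing, there are random variables $y_i$ of law $\mu_i$ such that each pair $(y_0,y_i)$ is an optimal coupling. For weights $\lambda_1,\lambda_2,\lambda_3\ge0$ of sum one we have $\sum_{1\le i<j}\lambda_i\lambda_j|y_i-y_j|^2\le\sum_{i\ge1}\lambda_i|y_i-y_0|^2$. Hence
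\[
\sum_{1\le i<j}\lambda_i\lambda_jW_2^2(\mu_i,\mu_j)\le\sum_{i\ge1}\lambda_iW_2^2(\mu_i,\mu_0).
\]
By \ref{F1}, the seminorm $\|\cdot\|=\md_xv$ inherits this inequality for a.e.\ $x$. Apply it to the points $0,a,-a,b$ with weights $\frac{1-t}2,\frac{1-t}2,t$, simplify and let $t\to0$. We find
\[
\|a+b\|^2+\|a-b\|^2\le2\|a\|^2+2\|b\|^2.
\]
The same bound for the pair $a+b$, $a-b$ gives equality, which proves \ref{A2}.

On a compact submanifold the two distances are bi-Lipschitz equivalent and assign the same speed to curves in $Y$. By \eqref{eq:lisini} they assign the same speed to curves in $\PP(Y)$, and by \ref{F3} the metric differentials agree. Nash's embedding theorem then gives \ref{A2} for compact manifolds.
\end{proof}

\section{Proof of the main results}\label{s4}

In this section $u$ is harmonic, and we write $g=g_u$ and $e=e_u$, with Borel representatives fixed. We first estimate the energy of the averaged map $u_\eps$ (Lemma~\ref{lem:average}). We then expand this estimate in $\eps$. Since $g$ is only integrable, all derivatives must fall on the test functions (Lemma~\ref{lem:taylor}). The outcome is a pair of linear conditions on $g$ (Proposition~\ref{prop:key}), from which Theorems~\ref{thm:holder}--\ref{thm:sing} follow by suitable choices of test functions.

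Let $Z$ be uniformly distributed on the sphere of radius $\sqrt d$ in $\R^d$, so that $\EE Z=0$ and $\EE[Z\otimes Z]=\Id$.

\begin{lem}\label{lem:average}
Let $\eta\in C_c^\infty(\Omega)$ and $b\in C_c^\infty(\R^d,\R^d)$, and set
\[
A_i:=\be_i\otimes b-b\otimes\be_i,\qquad M_i:=\partial_i\eta\,\Id+\eta A_i.
\]
For small $\eps$, the map $u_\eps(x):=\bary\big(\Law u(x+\eps\eta(x)Z)\big)$ belongs to $H^1(\Omega,\X)$, has the same trace as $u$, and satisfies
\begin{equation}\label{eq:average}
2\Dir(u_\eps)\le\sum_{i=1}^d\EE\int_\Omega g(x+\eps\eta Z)\big[\be_i+\eps M_iZ\big]\,\rd x.
\end{equation}
\end{lem}

\begin{proof}
For each $i$, let $R_i$ solve the linear differential equation $\partial_iR_i=A_iR_i$ with $R_i=\Id$ on $\{x_i=0\}$. Since $A_i$ is antisymmetric, $R_i$ is a smooth field of rotations. For small $\eps$ and $|z|=\sqrt d$, the maps
\[
\Phi^i_z(x):=x+\eps\eta(x)R_i(x)z
\]
are uniformly bi-Lipschitz diffeomorphisms of $\Omega$, and $\partial_i\Phi^i_z=\be_i+\eps M_iR_iz$. For fixed $x$, the vector $R_i(x)Z$ has the same law as $Z$. Therefore
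\[
u_\eps(x)=\bary\big(\Law u(\Phi^i_Z(x))\big)\qquad\text{for every }i.
\]
By Fubini's theorem and \ref{A1}, $u_\eps$ is well defined a.e.\ and belongs to $L^2(\Omega,\X)$. It equals $u$ outside the support of $\eta$.

Using \ref{A1}, then \ref{F2}--\ref{F3} for $u\circ\Phi^i_z$, and finally Minkowski's inequality, we get
\[
\sfd(u_\eps(x),u_\eps(x+t\be_i))\le\Big(\EE\,\sfd^2\big(u(\Phi^i_Z(x)),u(\Phi^i_Z(x+t\be_i))\big)\Big)^{1/2}\le\int_0^th_i(x+s\be_i)\,\rd s,
\]
where
\[
h_i(x)^2:=\EE\,g(x+\eps\eta R_iZ)\big[\be_i+\eps M_iR_iZ\big]=\EE\,g(x+\eps\eta Z)\big[\be_i+\eps M_iZ\big].
\]
The functions $h_i$ are in $L^2(\Omega)$. By \ref{F3}, $u_\eps\in H^1(\Omega,\X)$ and $\md_xu_\eps(\be_i)\le h_i(x)$. By \ref{A2}, $e_{u_\eps}\le\sum_ih_i^2$.
\end{proof}

\begin{lem}\label{lem:taylor}
Let $f\in L^1(\Omega)$, $\phi\in C^\infty(\overline\Omega)$ and $\zeta\in C_c^\infty(\Omega,\R^d)$. As $\eps\to0$,
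\[
\int_\Omega f(x+\eps\zeta)\,\phi\,\rd x=\int_\Omega f\Big(\phi-\eps\dive(\phi\zeta)+\frac{\eps^2}2\sum_{j,k}\partial_j\partial_k(\phi\zeta_j\zeta_k)\Big)\rd x+O(\eps^3).
\]
The remainder is uniform when $\phi$ and $\zeta$ depend smoothly on a parameter in a compact set, with $\zeta$ supported in a fixed compact set.
\end{lem}

\begin{proof}
After a change of variables the left-hand side equals $\int_\Omega fK_\eps$, where $K_\eps(x)$ is smooth in $(\eps,x)$ and independent of $f$. We expand $K_\eps$ in $\eps$, uniformly in $x$. The coefficients are identified by taking $f\in C_c^\infty(\Omega)$, in which case the formula follows from Taylor's theorem and integration by parts.
\end{proof}

\begin{prop}\label{prop:key}
Let $\zeta,b:\Omega\to\R^d$ and $\eta:\Omega\to\R$ be Lipschitz, with $\zeta$ and $\eta$ compactly supported. Then
\begin{align}
\int_\Omega e\dive\zeta&=2\int_\Omega g:D\zeta,\label{eq:stationary}\\
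\int_\Omega e\dive(\eta^2b)&\le\int_\Omega\Big(e|\nabla\eta|^2+e\,\eta^2|b|^2+(d-2)\,\eta^2g[b]\Big).\label{eq:stable}
\end{align}
\end{prop}

Identity \eqref{eq:stationary} is the classical stationarity condition. The new information is \eqref{eq:stable}.

\begin{proof}
By mollification and dominated convergence we may assume that $\zeta,\eta,b$ are smooth and compactly supported. By \ref{F2}, the competitor $u(x+\eps\zeta(x))$ has energy
\[
\frac12\int_\Omega g(x+\eps\zeta):(\Id+\eps D\zeta)(\Id+\eps D\zeta)^T\rd x.
\]
Its derivative at $\eps=0$ must vanish. By Lemma~\ref{lem:taylor} this is \eqref{eq:stationary}.

Now let $L_z$ be the matrix whose $i$-th column is $M_iz$, that is,
\[
L_z=z\otimes\nabla\eta+\eta\langle b,z\rangle\Id-\eta\,b\otimes z.
\]
Minimality and \eqref{eq:average} give
\[
\int_\Omega e\le\EE\int_\Omega g(x+\eps\eta Z):\big(\Id+\eps(L_Z+L_Z^T)+\eps^2L_ZL_Z^T\big)\,\rd x.
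\]
We expand with Lemma~\ref{lem:taylor}. The terms of order $\eps$ are linear in $Z$ and have zero mean. Hence the coefficient of $\eps^2$ is non-negative:
\begin{equation}\label{eq:order2}
0\le\int_\Omega\Big(g:\EE[L_ZL_Z^T]-g:\EE\big[(Z\cdot\nabla)\big(\eta(L_Z+L_Z^T)\big)\big]+e\dive(\eta\nabla\eta)\Big).
\end{equation}
Since $A_i$ is antisymmetric, $M_iM_i^T=(\partial_i\eta)^2\Id+\eta^2A_iA_i^T$. Moreover
\[
A_iA_i^T=|b|^2\be_i\otimes\be_i-b_i(\be_i\otimes b+b\otimes\be_i)+b\otimes b.
\]
Summing over $i$,
\[
\EE[L_ZL_Z^T]=\sum_iM_iM_i^T=\big(|\nabla\eta|^2+\eta^2|b|^2\big)\Id+(d-2)\,\eta^2\,b\otimes b.
\]
So the first term in \eqref{eq:order2} produces the right-hand side of \eqref{eq:stable}.

For the second term, set $\zeta:=\eta\nabla\eta-\eta^2b$. Then $\eta(L_z+L_z^T)=z\otimes\zeta+\zeta\otimes z+2\langle\eta^2b,z\rangle\Id$, whence
\[
g:\EE\big[(Z\cdot\nabla)\big(\eta(L_Z+L_Z^T)\big)\big]=2g:D\zeta+2e\dive(\eta^2b).
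\]
By \eqref{eq:stationary}, the integral of this expression is $\int e\dive(\eta\nabla\eta)+\int e\dive(\eta^2b)$. Substituting in \eqref{eq:order2} proves \eqref{eq:stable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Fix $\eta\in C_c^\infty(\Omega)$ and a standard mollifier $\varrho_\tau$. Inequality \eqref{eq:stable} is linear in $g$, invariant under translations, and trivially true for the constant field $\Id$. For small $\tau$ it therefore holds, near the support of $\eta$, for $g_\tau:=g*\varrho_\tau+\tau\Id$. The trace $e_\tau$ of $g_\tau$ is smooth and positive, and $g_\tau[b]\le e_\tau|b|^2$. Thus
\[
-\int\eta^2\,b\cdot\nabla e_\tau\le\int e_\tau|\nabla\eta|^2+(d-1)\int e_\tau\eta^2|b|^2.
\]
The choice $b=-\nabla e_\tau/(2(d-1)e_\tau)$ gives $\int\eta^2|\nabla\sqrt{e_\tau}|^2\le(d-1)\int e_\tau|\nabla\eta|^2$. As $\tau\to0$ we have $\sqrt{e_\tau}\to|\nabla u|$ in $L^2_\loc$, and we conclude by lower semicontinuity.
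\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Set $m:=d-2+2\alpha$. We claim that if $B_1\subset\Omega$ and $\rho<1/2$, then
\begin{equation}\label{eq:decay}
J_0:=\rho^{-m}\int_{B_\rho}e\le CJ,\qquad\text{where }J:=\int_{B_1}e.
\end{equation}
Let $\psi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, let $\kappa\in(0,1]$, and write $s:=\max\{|x|,\rho\}$. We use the test functions
\[
\zeta:=\psi^2s^{-m}x,\qquad\eta:=\psi s^{1-m/2},\qquad b:=\kappa s^{-2}x,
\]
for which $\eta^2b=\kappa\zeta$. The region $B_1\setminus B_{1/2}$ contributes at most $CJ$ to each integral. Put
\[
J_1:=\int_{B_{1/2}\setminus B_\rho}|x|^{-m}e,\qquad J_2:=\int_{B_{1/2}\setminus B_\rho}|x|^{-m}g\big[x/|x|\big].
\]
Identity \eqref{eq:stationary} gives $(d-2)J_0-2\alpha J_1+2mJ_2\le CJ$, so that
\begin{equation}\label{eq:radial}
J_2\le\frac\alpha mJ_1+CJ.
\end{equation}
On $B_\rho$ we have $\nabla\eta=0$ and $\eta^2|b|^2\le\kappa^2\rho^{-m}$. Hence \eqref{eq:stable} gives
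\[
\kappa dJ_0+2\kappa(1-\alpha)J_1\le(d-1)\kappa^2J_0+\Big(\big(\tfrac m2-1\big)^2+\kappa^2\Big)J_1+(d-2)\kappa^2J_2+CJ.
\]
Insert \eqref{eq:radial}, and choose $\kappa=(1-\alpha)/\Lambda$ with $\Lambda:=1+(d-2)\alpha/m$. Since $\kappa d-(d-1)\kappa^2\ge\kappa$, we obtain
\[
\kappa J_0+\left[\frac{(1-\alpha)^2}\Lambda-\Big(\frac m2-1\Big)^2\right]J_1\le CJ.
\]
For $d=2$ the bracket vanishes for every $\alpha$. For $d=3,4,5$ we have $\Lambda\le1+\alpha$, and respectively
\[
\frac{(1-\alpha)^2}{1+\alpha}=\frac1{10},\ \frac9{35},\ \frac8{15},\qquad\Big(\frac m2-1\Big)^2=\frac1{100},\ \frac4{25},\ \frac{49}{100}.
\]
The bracket is thus non-negative in all cases, which proves \eqref{eq:decay}.

By translation and scaling, \eqref{eq:decay} holds on every ball in $\Omega$. For $p\in\X$, the function $\sfd(u,p)$ has gradient bounded by $|\nabla u|$. By Morrey's lemma it satisfies the H\"older bound in \eqref{eq:holder} off a null set, uniformly in $p$. Letting $p$ range over a countable dense set gives \eqref{eq:holder} for $u$ off a null set. The continuous representative exists because $\X$ is complete.
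\end{proof}

We now assume $d\ge6$. Testing \eqref{eq:stationary} with $\zeta=(\max\{|x|,r\}^{2-d}-R^{2-d})^+x$ and translating gives the monotonicity formula
\begin{equation}\label{eq:mono}
\theta(x_0,R)-\theta(x_0,r)=2\int_{B_R(x_0)\setminus B_r(x_0)}\frac{g(x)[x-x_0]}{|x-x_0|^d}\,\rd x,\qquad0<r<R.
\end{equation}
For $\delta\in(0,1)$, we say that $x$ is \emph{$\delta$-pinched at scale $r$} if $B_{r/\delta}(x)\subset\Omega$ and $\theta(x,\delta r)>(1-\delta)\,\theta(x,r/\delta)$.

\begin{lem}\label{lem:pinch}
For every $\eps\in(0,1)$ there is $\delta=\delta(d,\eps)\in(0,1)$ with the following property. If $x_0$ is $\delta$-pinched at scale $r$, then the points of $B_r(x_0)$ that are $\delta$-pinched at scale $r$ all lie within distance $\eps r$ of one affine subspace of dimension $d-6$.
\end{lem}

\begin{proof}
Suppose that this fails along $\delta_j\to0$. We translate, dilate and multiply $g$ by constants. This yields fields $g_j$ satisfying \eqref{eq:stationary}--\eqref{eq:stable}, with $\theta_j(0,1)=1$, and points $0=x_j^0,x_j^1,\dots,x_j^{d-5}\in B_1$ that are $\delta_j$-pinched at scale $1$. Each point is at distance at least $\eps$ from the affine span of the previous ones.

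By pinching and \eqref{eq:mono}, the traces $e_j$ are bounded in $L^1_\loc(\R^d)$. By \eqref{eq:second} and Sobolev's embedding they are bounded in $L^{d/(d-2)}_\loc$. Along a subsequence, $g_j$ converges weakly in this space and $x_j^i\to x^i$. We denote the limit again by $g$, and its trace by $e$. It satisfies \eqref{eq:stationary}--\eqref{eq:stable} on $\R^d$, we have $\int_{B_1}e=1$, and each function $\theta(x^i,\cdot)$ is constant. By \eqref{eq:mono} and positivity, $g(x)(x-x^i)=0$ a.e.

The points $x^i$ span a linear subspace $L$ of dimension $d-5$. Write $x=x'+x''$ with $x'\in L^\perp\simeq\R^5$ and $x''\in L$. Then $g$ vanishes on $L$ and $g(x)x'=0$ a.e. For $\phi\in C_c^\infty(\R^d)$ and $\xi\in L$, identity \eqref{eq:stationary} with $\zeta=\phi\xi$ and with $\zeta=\phi x'$ reads
\begin{equation}\label{eq:cone}
\int e\,\partial_\xi\phi=0,\qquad\int e\dive(\phi x')=2\int e\phi.
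\end{equation}
So $e$ depends only on $x'$ and is homogeneous of degree $-2$.

In \eqref{eq:stable}, take $\eta$ supported away from $L$, and $b=x'/|x'|^2$ near its support. As $g[b]=0$, the second identity in \eqref{eq:cone} gives
\[
\int e\,\frac{\eta^2}{|x'|^2}\le\int e\,|\nabla\eta|^2.
\]
Choose $\eta=|x'|^{-1/2}f(\log|x'|)\,\psi(x''/R)$, with $f\in C_c^\infty(\R)$ and $\psi$ a cutoff function on $L$, and let $R\to\infty$. In polar coordinates on $\R^5$ we find
\[
\int_\R f^2\le\int_\R\Big(f'-\frac f2\Big)^2=\int_\R(f')^2+\frac14\int_\R f^2.
\]
This is false for slowly varying $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Fix a compact set $K\subset\Omega$ and $\tau\in(0,1)$. We show that $\mathcal H^s(\Sing(u)\cap K)=0$ for $s:=d-6+12\tau$. Let $\eps$ be small, to be fixed below, and let $\delta$ be given by Lemma~\ref{lem:pinch}. Set $r_j:=\eps^j\delta\dist(K,\partial\Omega)$. We call an index $j$ \emph{good} for $x\in K$ if $x$ is not $\delta$-pinched at scale $r_j$. Let $S_k$ be the set of points of $K$ with fewer than $\tau k$ good indices in $\{0,\dots,k-1\}$.

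Choose an integer $q$ with $\eps^q\le\delta^2$, so that $r_{j+q}/\delta\le\delta r_j$. If $x\in K\setminus S_k$, at least $\tau k/q$ of its good indices below $k$ are congruent modulo $q$. By monotonicity,
\[
\theta(x,\delta r_k)\le(1-\delta)^{\tau k/q}\,\theta(x,r_0/\delta).
\]
If this holds for all large $k$, then $x$ is regular. Hence every point of $\Sing(u)\cap K$ belongs to infinitely many $S_k$.

Split $S_k$ into at most $2^k$ classes according to the set of good indices below $k$, and let $T$ be one class. For $x\in T$ and $j<k$, the set $T\cap B_{r_j}(x)$ can be covered by $C\eps^{-d}$ balls of radius $r_{j+1}$ centered in $T$, where $C=C(d)$. If $j$ is not good, $C\eps^{6-d}$ balls suffice by Lemma~\ref{lem:pinch}. By induction on $j$, the set $S_k$ is covered by $C'(2C\eps^{6-d-6\tau})^k$ balls of radius $r_k$, with $C'$ independent of $k$. Therefore
\[
\mathcal H^s_\infty(S_k)\le C''\,(2C\eps^{6\tau})^k.
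\]
For small $\eps$ this is summable in $k$, and the claim follows.
\end{proof}

\section{Proof of the optimality results}\label{s5}

Here $\Omega=B_1$, and we write $x=r\omega$ with $\omega\in\Sp^{d-1}$. We bound the energy of an arbitrary competitor from below in two steps. The tangential part is estimated by duality, in the spirit of \cite{Bre,Lav}. The radial part is estimated by Hardy's inequality: for $a>1$, $\rho\in(0,1)$ and $h$ absolutely continuous with $h(1)=0$,
\begin{equation}\label{eq:hardy}
\int_\rho^1|h'|^2r^a\,\rd r\ge\frac{(a-1)^2}4\int_\rho^1|h|^2r^{a-2}\,\rd r.
\end{equation}
We denote by $P_\omega$ the orthogonal projection of $\R^d$ onto $\omega^\perp$, by $\angle$ the geodesic distance on spheres, and by $\mathsf m(\mu):=\int|y|^2\rd\mu$ the second moment. We also write $v_x$ for $v(x)$.

\begin{lem}\label{lem:dual}
Let $d\ge3$, and let $F\in C^1(\R^n,\R^d)$ satisfy $|DF(y)|\le C(1+|y|)$. Using the Frobenius norm, set
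\[
V(\omega,y):=2(d-1)\langle F(y),\omega\rangle-|P_\omega DF(y)|^2.
\]
Then every $v\in H^1(B_1,\PP(\R^n))$ satisfies $\int_{B_1}r^{-2}\mathsf m(v_x)\,\rd x<\infty$ and
\[
2\Dir(v)\ge\int_{B_1}\Big(g_v(x)[\omega]+\frac1{r^2}\int V(\omega,y)\,\rd v_x(y)\Big)\rd x.
\]
\end{lem}

\begin{proof}
The function $\mathsf m(v)^{1/2}=W_2(v,\delta_0)$ is in $H^1(B_1)$, so the first claim follows from Hardy's inequality. Since $|V|\le C(1+|y|^2)$, all the integrals converge.

For $\xi\in\R^d$, the functional $\mu\mapsto\int\langle F,\xi\rangle\rd\mu$ is Lipschitz on bounded subsets of $\PP(\R^n)$. Its pointwise Lipschitz constant at $\mu$ is at most $\|\nabla\langle F,\xi\rangle\|_{L^2(\mu)}$, as one sees by integrating along the segments of an optimal plan. By \ref{F3}, the map $f(x):=\int F\,\rd v_x$ belongs to $W^{1,1}(B_1,\R^d)$. Moreover, for a.e.\ $x$ and all $\xi$,
\[
\frac2r\langle Df\,\xi,\xi\rangle\le\frac2r\md_xv(\xi)\,\|\nabla\langle F,\xi\rangle\|_{L^2(v_x)}\le g_v[\xi]+\frac1{r^2}\int|\nabla\langle F,\xi\rangle|^2\rd v_x.
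\]
Sum over an orthonormal basis of $\omega^\perp$. The left-hand side becomes $2/r$ times the tangential divergence of $f$. The integral of this divergence over $\partial B_r$ is that of $(d-1)\langle f,\omega\rangle/r$. It remains to add $g_v[\omega]$ and integrate in $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
We have $e_{u_*}=5/r^2$. Let $v\in H^1(B_1,\PP(\Sp^5))$ have trace $\omega\mapsto\delta_\omega$. By Lemma~\ref{lem:wass} we may apply Lemma~\ref{lem:dual} to $v$, with $F$ smooth, compactly supported and equal to $y/|y|$ near $\Sp^5$. For $y\in\Sp^5$ and $w:=1-\langle y,\omega\rangle$,
\[
V(\omega,y)=10\langle y,\omega\rangle-\tr(P_\omega P_y)=10\langle y,\omega\rangle-4-\langle y,\omega\rangle^2=5-8w-w^2.
\]
Along a.e.\ ray, the function $h(r):=W_2(v_{r\omega},\delta_\omega)$ vanishes at $r=1$ and satisfies $|h'|^2\le g_v[\omega]$. Also $h^2=\int\angle(y,\omega)^2\rd v_{r\omega}$. By \eqref{eq:hardy} with $a=5$,
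\[
2\Dir(v)\ge2\Dir(u_*)+\int_{B_1}\frac1{r^2}\int\big(4\angle(y,\omega)^2-8w-w^2\big)\rd v_x(y)\,\rd x.
\]
With $t=\sqrt{w/2}$ we have $\angle(y,\omega)=2\arcsin t\ge2t+t^3/3$, hence $\angle(y,\omega)^2\ge2w+w^2/3$. The inner integrand is therefore at least $w^2/3$. So $\Dir(v)\ge\Dir(u_*)$, with equality only if $v=u_*$.
\end{proof}

The flat examples come from two submersions $\pi$ of a product manifold $\M$ onto a sphere.
\begin{enumerate}[label={(\alph*)}]
\item $\M=SO(6)^N\subset\R^{36N}$ and $\pi(y)=y_1\cdots y_N\be_1\in\Sp^5$. Here each factor $\R^{36}$ carries the Euclidean norm $|A|^2=\frac12\tr(A^TA)$.
\item $\M=(\Sp^7)^N\subset\Oc^N=\R^{8N}$ and $\pi(y)=(\cdots(y_1y_2)\cdots)y_N\in\Sp^7$, where $\Oc$ denotes the octonions. We only use that their product is bilinear and that $|ab|=|a||b|$.
\end{enumerate}
Let $\nu_\omega$ be the conditional law of the uniform probability on $\M$ given $\pi=\omega$, chosen continuous in $\omega$. Lemma~\ref{lem:fibres} shows that in both cases
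\begin{equation}\label{eq:fibres}
W_2(\nu_\omega,\nu_{\omega'})\le\angle(\omega,\omega')/\sqrt N.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
(i) We use (a). For $A,B\in SO(6)$, the non-zero singular values of $A-B$ come in equal pairs, so the operator norm of $A-B$ is at most $|A-B|$. Hence $|\pi(y)-\pi(y')|\le\sum_i|y_i-y_i'|\le\sqrt N|y-y'|$. We dilate $\M$, $\pi$ and $\nu_\omega$ by the factor $\sqrt N$, and call the results $\M_N$, $\pi_N$ and $\nu^N_\omega$. Then $\pi_N:\M_N\to\Sp^5$ is $1$-Lipschitz for the Euclidean distances. By \eqref{eq:fibres}, the map $x\mapsto\nu^N_{x/|x|}$ has energy at most $\Dir(u_*)$.

Let $D$ be a closed ball containing $\M_N$. By \ref{F4} there is a minimizer $u_N$ valued in $\PP(D)$ with trace $\omega\mapsto\nu^N_\omega$. It is harmonic in $\PP(\R^{36N})$, since the projection onto $D$ is $1$-Lipschitz. Moreover $\Dir(u_N)\le\Dir(u_*)$.

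For small $t$, the nearest-point projection onto $SO(6)$ is $(1+Ct)$-Lipschitz on the $t$-neighborhood of $SO(6)$ \cite[Theorem 4.8]{Fed}. Applied to each factor, it retracts the $N^{1/4}$-neighborhood of $\M_N$ onto $\M_N$, with Lipschitz constant $1+CN^{-1/4}$. Compose this retraction with $\pi_N$, extend by Kirszbraun's theorem, and project onto the closed unit ball. This gives a $(1+CN^{-1/4})$-Lipschitz map $\Pi_N:\R^{36N}\to\overline B_1\subset\R^6$ that extends $\pi_N$ and sends that neighborhood into $\Sp^5$.

The maps $v_N:=(\Pi_N)_\#u_N$ have trace $\omega\mapsto\delta_\omega$, and $\limsup\Dir(v_N)\le\Dir(u_*)$. The functions
\[
x\mapsto\Big(\int\dist^2(y,\M_N)\,\rd(u_N)_x(y)\Big)^{1/2}
\]
belong to $H^1_0(B_1)$, with gradient bounded by $|\nabla u_N|$. The inequalities of Poincar\'e and Chebyshev then give $\int_{B_1}(v_N)_x(\overline B_1\setminus\Sp^5)\,\rd x\le CN^{-1/2}$. By \ref{F4}, a subsequence of $(v_N)$ converges in $L^2$ to a map valued in $\PP(\Sp^5)$, with the trace of $u_*$ and energy at most $\Dir(u_*)$. By Lemma~\ref{lem:wass} and Theorem~\ref{thm:sphere}, this limit is $u_*$. A common modulus of continuity for the maps $u_N$ on $B_{1/2}$ would pass to $u_*$, which is impossible.

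\medskip
(ii) We use (b), and identify $\R^7$ with a hyperplane of $\Oc$. Set $\lambda:=6/N^2$ and $\alpha:=\alpha_N$, so that $\alpha(\alpha+5)=\lambda$. For $\omega\in\Sp^6$, let $u_{r\omega}$ be the image of $\nu_\omega$ under $y\mapsto r^\alpha y$. Then $W_2(u_x,\delta_0)=\sqrt Nr^\alpha$. By \eqref{eq:fibres} the boundary values are Lipschitz and $e_u\le N(\alpha^2+\lambda)r^{2\alpha-2}$. Consequently
\begin{equation}\label{eq:upper}
2\Dir(u)\le|\Sp^6|\,N\,\frac{\alpha^2+\lambda}{5+2\alpha}=|\Sp^6|\,\alpha N.
\end{equation}

Let $v$ have the same trace as $u$. For large $N$, Lemma~\ref{lem:potential} provides an admissible $F$ such that $V(\omega,y)\ge\lambda|y|^2-\frac{25}4|y-y'|^2$ for all $y$ and all $y'$ in the support of $u_{r\omega}$. We integrate this against an optimal plan between $v_x$ and $u_x$, and apply Lemma~\ref{lem:dual}:
\begin{equation}\label{eq:lower}
2\Dir(v)\ge\int_{\Sp^6}\int_0^1\Big(r^6g_v[\omega]+\lambda r^4\mathsf m(v_{r\omega})-\frac{25}4r^4W_2^2(v_{r\omega},u_{r\omega})\Big)\rd r\,\rd\omega.
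\end{equation}
For a.e.\ $\omega$ and any $\rho\in(0,1)$, let $(\gamma_r)_{r\in[\rho,1]}$ represent the curve $r\mapsto v_{r\omega}$ as in \eqref{eq:lisini}. Then $\gamma_1$ has law $\nu_\omega$, and $r^\alpha\gamma_1$ has law $u_{r\omega}$. With $h_r:=r^{-\alpha}\gamma_r-\gamma_1$ we have the identity
\[
r^6|\dot\gamma_r|^2+\lambda r^4|\gamma_r|^2=r^{6+2\alpha}|\dot h_r|^2+\frac{\rd}{\rd r}\big(\alpha r^5|\gamma_r|^2\big).
\]
Integrate, use \eqref{eq:hardy} with $a=6+2\alpha$, and take expectations. Since $\EE\,r^{2\alpha}|h_r|^2\ge W_2^2(v_{r\omega},u_{r\omega})$, we get
\[
\int_\rho^1\big(r^6g_v[\omega]+\lambda r^4\mathsf m(v_{r\omega})\big)\rd r\ge\alpha N-\alpha\rho^5\mathsf m(v_{\rho\omega})+\frac{25}4\int_\rho^1r^4W_2^2(v_{r\omega},u_{r\omega})\,\rd r.
\]
For a.e.\ $\omega$ the function $r^4\mathsf m(v_{r\omega})$ is integrable on $(0,1)$, so $\rho^5\mathsf m(v_{\rho\omega})\to0$ along some sequence $\rho\to0$. The inner integral in \eqref{eq:lower} is therefore at least $\alpha N$. Comparing with \eqref{eq:upper} gives $\Dir(v)\ge\Dir(u)$.

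\medskip
(iii) For $N\ge N_0$, let $u^N$ be the map from (ii), dilated in the target by $2^{-N}$. Let $U_x$ be the product of the measures $u^N_x$ on $\bigoplus_{N\ge N_0}\R^{8N}\simeq\ell^2$. For two measures on this Hilbert sum, $W_2^2$ is at least the sum of the squared distances between their marginals, with equality for products. By \ref{F3} and Minkowski's inequality, $\Dir(U)\le\sum_N\Dir(u^N)<\infty$. A competitor $v$ with marginals $v^N$ satisfies
\[
\Dir(v)\ge\sum_N\Dir(v^N)\ge\sum_N\Dir(u^N).
\]
So $U$ is harmonic. Finally, $W_2^2(U_x,\delta_0)=\sum_N4^{-N}N|x|^{2\alpha_N}$ tends to zero as $x\to0$, more slowly than any power of $|x|$.
\end{proof}

\appendix
\section{Two technical lemmas}\label{ap}

\begin{lem}\label{lem:fibres}
Estimate \eqref{eq:fibres} holds in cases {\rm(a)} and {\rm(b)}.
\end{lem}

\begin{proof}
Let $K$ be the antisymmetric matrix generating the unit-speed rotation of a $2$-plane containing $\omega$ and $\omega'$. Orient it so that $\exp(tK)\omega=\omega'$ for $t=\angle(\omega,\omega')$.

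As a function of $y_i$ alone, $\pi(y)=O_iy_iw_i$ in case (a) and $\pi(y)=O_iy_i$ in case (b). Here the orthogonal matrix $O_i$ and the unit vector $w_i$ depend only on the other variables. Let $T_i$ be the vector field on $\M$ whose only non-zero component is the $i$-th one, equal to $O_i^{-1}KO_iy_i$. It rotates the $i$-th factor and fixes the others, so it is divergence-free. Moreover $|T_i|\le1$ and $D\pi\,T_i=K\pi$.

The field $T:=\frac1N\sum_iT_i$ is thus divergence-free, with $D\pi\,T=K\pi$ and $|T|\le N^{-1/2}$. Its flow at time $t$ preserves the uniform measure and covers the rotation $\exp(tK)$. It therefore sends $\nu_\sigma$ to $\nu_{\exp(tK)\sigma}$ for a.e.\ $\sigma$, and for all $\sigma$ by continuity. It moves points by at most $t/\sqrt N$.
\end{proof}

\begin{lem}\label{lem:potential}
Consider case {\rm(b)} with $d=7$ and $N$ large. There is $F\in C^1(\R^{8N},\R^7)$ with $|DF(y)|\le C|y|$ such that the function $V$ of Lemma~\ref{lem:dual} satisfies
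\[
V(\omega,y)\ge\frac6{N^2}|y|^2-\frac{25}4|y-y'|^2
\]
for all $\omega\in\Sp^6$, $y\in\R^{8N}$, $\ell>0$ and $y'\in\ell\,\pi^{-1}(\omega)$.
\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $\Oc$ onto $\R^7$. When all $y_i\ne0$, set
\[
\chi:=\Big(\sum_i|y_i|^{-2}\Big)^{-1},\qquad q_i:=\frac\chi{|y_i|^2},\qquad p:=\pi\Big(\frac{y_1}{|y_1|},\dots,\frac{y_N}{|y_N|}\Big),\qquad F:=\chi\,\Pi p.
\]
Set $F=0$ otherwise. We have $\sum_iq_i=1$, and $\chi\le|y|^2/N^2$ by the Cauchy--Schwarz inequality. Since $\pi$ is an isometry in each variable, for every unit vector $\xi$,
\[
|\nabla\langle p,\xi\rangle|^2=\frac{1-\langle p,\xi\rangle^2}\chi,\qquad|\nabla\chi|^2=4\chi\sum_iq_i^3,\qquad\nabla\chi\perp\nabla\langle p,\xi\rangle.
\]
In particular $|F|\le\min_i|y_i|^2$ and $|DF|\le C\min_i|y_i|$, so $F$ is $C^1$ on $\R^{8N}$. Summing over an orthonormal basis of $\omega^\perp\subset\R^7$ gives
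\begin{equation}\label{eq:V}
V(\omega,y)=6\chi-6\chi|p-\omega|^2+\chi\,|P_\omega\Pi p|^2\Big(1-4\sum_iq_i^3\Big).
\end{equation}

By homogeneity and continuity we may assume that $\ell=1$ and that all $y_i\ne0$. Let $\delta:=|y-y'|$. Since $6<25/4$, it suffices to prove
\begin{equation}\label{eq:goal}
\frac6{N^2}|y|^2-V\le(6+o(1))\,\delta^2,
\end{equation}
where $o(1)\to0$ as $N\to\infty$, uniformly in all other variables.

Suppose first that $\delta^2\ge9/N$. By \eqref{eq:V} we have $V\ge-21\chi$. Also $|y|^2\le2N+2\delta^2$. Hence
\[
\frac6{N^2}|y|^2-V\le\frac{27}{N^2}|y|^2\le\frac{54}N+\frac{54}{N^2}\delta^2\le\Big(6+\frac{54}{N^2}\Big)\delta^2.
\]

Suppose now that $\delta^2<9/N$. Then $|y_i|=1+o(1)$ for all $i$, so that $\chi$ and all the $q_i$ equal $(1+o(1))/N$. The last term in \eqref{eq:V} is then non-negative. Changing one factor at a time,
\[
|p-\omega|\le\sum_i\Big|\frac{y_i}{|y_i|}-y_i'\Big|\le\sum_i\frac{|y_i-y_i'|}{|y_i|^{1/2}}\le(1+o(1))\sqrt N\,\delta.
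\]
Thus $6\chi|p-\omega|^2\le(6+o(1))\delta^2$. Finally, Lagrange's identity gives
\[
\frac{|y|^2}{N^2}-\chi=\frac\chi{N^2}\sum_{i<j}\Big(\frac{|y_i|}{|y_j|}-\frac{|y_j|}{|y_i|}\Big)^2\le\frac C{N^3}\sum_{i<j}\big(|y_i|-|y_j|\big)^2\le\frac C{N^2}\,\delta^2.
\]
The last two bounds and \eqref{eq:V} prove \eqref{eq:goal}.
\end{proof}

\end{document}
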